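\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator*{\avg}{avg}

\begin{document}

\title{The balanced excited random walk in the plane is recurrent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The balanced excited random walk on $\Z^2$ takes a fair vertical step on its first visit to a site and a fair horizontal step on every later visit. We prove the conjecture of Benjamini, Kozma and Schapira that it visits every site infinitely often. We also show that its range at time $n$ has order $n/\log^2n$. Along the way we prove that every nearest-neighbour martingale on $\Z^2$ has expected range $O(n/\log n)$, which answers another of their questions. Finally, we prove P\'olya's theorem for excited random walks in stationary ergodic, uniformly elliptic, balanced cookie environments: they are recurrent for $d=2$ and transient for $d\ge3$.
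\end{abstract}

\maketitle

\section{Introduction}

An excited random walk chooses each step from a law, called a cookie, that depends on its position and on the number of visits it has made there. Benjamini and Wilson \cite{BW} proved that a drift on first visits makes the walk on $\Z^d$, $d\ge2$, transient. Zerner \cite{Zer} extended this to all i.i.d.\ uniformly elliptic environments in which each cookie has nonnegative drift in a direction $\ell$ and the mean total drift per site in that direction is positive. These arguments depend on the drift, and much less is known when it vanishes. See the survey \cite{KZ}.

The basic driftless models are the walks $M(d_1,d_2)$ on $\Z^{d_1+d_2}$ of Benjamini, Kozma and Schapira \cite{BKS}. On its first visit to a site, such a walk takes a simple random walk step in $d_1$ fixed coordinates. On later visits it takes one in the other $d_2$ coordinates. Transience is clear if $\max(d_1,d_2)\ge3$. It was proved for $M(2,2)$ in \cite{BKS}, for $M(1,2)$ by Peres, Schapira and Sousi \cite{PSS}, and recently for $M(2,1)$ by Peres and Qin \cite{PQ}.

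The remaining case is $M(1,1)$, which was conjectured in \cite{BKS} to be recurrent. We call it the \emph{balanced excited random walk} (BERW), and we let first departures be vertical and later departures horizontal. For a walk $(Z_t)$, write $R_n=\#\{Z_0,\dots,Z_{n-1}\}$. The best previous results on BERW are due to Angel, Holmes and Ram\'irez \cite{AHR}. They proved that almost surely the set of sites visited infinitely often is either empty or all of $\Z^2$. They also proved that $\E R_n=O(n/\sqrt{\log\log n})$, and that $R_n\ge n^{4/7}/\log^2n$ with high probability. Qin \cite{Qin} recently proved recurrence of the different walk whose later departures are ordinary planar simple random walk steps, and of other balanced perturbations of simple random walk with small total strength per site.

\subsection*{Results}

\begin{theorem}\label{t:rec}
Almost surely, BERW visits every site of $\Z^2$ infinitely often.
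\end{theorem}

\begin{theorem}\label{t:range}
There are constants $0<c<C<\infty$ such that BERW satisfies
\[
 \frac{cn}{\log^2n}\le \E R_n\le \frac{Cn}{\log^2n}\qquad(n\ge2).
\]
Moreover, the random variables $R_n\log^2n/n$, $n\ge2$, and their reciprocals are tight.
\end{theorem}

It was asked in \cite{AHR} whether $\log R_n/\log n$ converges in probability, and the simulations there suggested a limit near $0.78$. By Theorem \ref{t:range} the limit exists and equals $1$.

Benjamini, Kozma and Schapira also asked whether a controller who chooses the axis of each step, knowing the past, can obtain a range significantly larger than that of simple random walk. The best previous bound was $O(n/\sqrt{\log\log n})$ \cite{AHR}. The answer is no.

\begin{theorem}\label{t:mart}
There is a constant $C$ such that every nearest-neighbour martingale on $\Z^2$ satisfies $\E R_n\le Cn/\log n$ for $n\ge2$.
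\end{theorem}

The last result concerns the general model of \cite{Zer}. Given an environment $\omega$, the walk moves from $z$ to $z+e$, $|e|=1$, with probability $\omega(z,e,i)$ on its $i$-th visit to $z$.

\begin{theorem}\label{t:polya}
Let $(\omega(z,\cdot,\cdot))_{z\in\Z^d}$ be stationary and ergodic. Suppose that for some $\kappa>0$, almost surely $\omega(z,e,i)=\omega(z,-e,i)\ge\kappa$ for all $z,e,i$.
\begin{enumerate}
\item If $d=2$, the walk almost surely visits every site infinitely often.
\item If $d\ge3$, the walk is transient. The expected number of visits to any site, averaged over $\omega$, is at most $C(d,\kappa)$.
\end{enumerate}
\end{theorem}

There is no restriction on the number of cookies or on their total strength. Theorem \ref{t:polya} was known when $\omega$ does not depend on $i$ \cite[Theorem 3.3.22]{Zei}. Transience for $d\ge3$ was known when only two step laws are used, while a general adapted choice among three laws can be recurrent in three dimensions \cite{PPS}.

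Combining Theorem \ref{t:polya} with \cite[Theorem 1]{Zer} gives the planar counterpart of Zerner's criterion for strips. In an i.i.d.\ uniformly elliptic environment on $\Z^2$ whose drifts are nonnegative multiples of a fixed vector, the walk is recurrent if and only if the mean total drift per site is zero.

\subsection*{Method}

Section \ref{s:upper} shows that a planar martingale comes within $2^{-j}$ times its typical size of only a fraction $O(1/j)$ of the surrounding region. This holds uniformly under rescaling of one axis.

Section \ref{s:lower} tests the discrete It\^o formula for BERW against the solution of an obstacle problem built from the walk's own local time. This gives the lower bound on the range. It also shows that a positive fraction of the range consists of sites that are visited many times or lie next to almost fully visited horizontal segments.

Section \ref{s:rec} runs many walks, on many scales, with one family of instructions. Because the two preceding estimates match, these walks produce such sites with positive density. A counting argument shows that this is impossible in the transient case.

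Section \ref{s:polya} proves Theorem \ref{t:polya} by an exact identity relating an excited walk to a Markov chain in a random environment.

Several tools are borrowed. Stacks of instructions and cycle popping come from Diaconis and Fulton \cite{DF} and Wilson \cite{W}. Stacks were applied to BERW in \cite{AHR}, and our final counting argument uses their idea of exploiting the fluctuations of the number of vertical arrivals in a row. The obstacle problem is the divisible sandpile of Levine and Peres \cite{LP}, run separately in each column. The use of many aspect ratios in Section \ref{s:lower} was suggested by Shor's matching theorem; see \cite{T}.

\subsection*{Notation}

Constants $c,C$ are positive and absolute unless stated otherwise. We write $\ip fg=\sum_zf(z)g(z)$, $f(Q)=\sum_{z\in Q}f(z)$, and
\[
 D_if(z)=f(z+e_i)-f(z),\qquad \Delta_if(z)=f(z+e_i)-2f(z)+f(z-e_i).
\]
Let $Z_t=(X_t,Y_t)$ be a nearest-neighbour martingale with a deterministic starting point. Write $Z_{t+1}-Z_t=\sigma_{t+1}e_{i_t}$. After enlarging the filtration, we may assume that $i_t$ is known at time $t$ and that $\sigma_{t+1}$ is conditionally a fair sign.

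Given a bounded stopping time $\tau$, let $h(z)$ and $v(z)$ be the numbers of horizontal and vertical departures from $z$ at times $t<\tau$. Put $H=h(\Z^2)$ and $V=v(\Z^2)$. Let $\xi_i(z)$ be the sum of the signs of these departures along $e_i$, and let $\zeta_i(z)=\xi_i(z)+\xi_i(z+e_i)$. Summing over steps gives
\begin{equation}\label{ito}
 2f(Z_\tau)-2f(Z_0)=\ip h{\Delta_1f}+\ip v{\Delta_2f}+\ip{\zeta_1}{D_1f}+\ip{\zeta_2}{D_2f}.
\end{equation}
This identity is pathwise, so $f$ may depend on the whole path. For BERW,
\begin{equation}\label{rule}
 v\in\{0,1\},\qquad h=0\ \text{ on }\{v=0\},\qquad V=R_\tau .
\end{equation}

\section{An upper bound for all planar martingales}\label{s:upper}

Fix integers $a,m\ge1$. For $0\le j\le m$, partition $\Z^2$ into the grid of translates of $[0,a2^{m-j})\times[0,2^{m-j})$. We call these rectangles \emph{cells of depth $j$}.

\begin{prop}\label{p:cells}
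Let $Z$ be a nearest-neighbour martingale and let $\tau$ be a bounded stopping time with $\E(H/a^2+V)\le4^m$. The number $N_j$ of cells of depth $j$ hit by $Z_0,\dots,Z_\tau$ satisfies
\[
 \E N_j\le \frac{C4^j}{j+1}\qquad(0\le j\le m).
\]
The constant does not depend on $a$.
\end{prop}

\begin{proof}
For a cell $Q$ of height $L$, define its occupation densities by
\[
 \rho(Q)=\Bigl(\frac{h(Q)}{a^2L^2},\frac{v(Q)}{L^2}\Bigr),\qquad r(Q)=|\rho(Q)|,
\]
where $|\cdot|$ is the $\ell^1$ norm. Let $Q[i]$ be the set of the $4^i$ subcells $i$ generations below $Q$. Then $\rho(Q)$ is the average of $\rho$ over $Q[i]$. For a function $F$ of cells, put
\[
 [F]_j=4^{-j}\,\E\sum_{Q\text{ of depth }j}F(Q).
\]
Thus $[r]_j\le1$. Set $p_j=4^{-j}\E N_j$, which is nonincreasing in $j$, and $q_j=[\one\{r\ge1/36\}]_j\le36$.

The idea is that the martingale noise forces $\rho$ to fluctuate at every depth, and these fluctuations decrease the average of $\sqrt\rho$.

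\smallskip\noindent\emph{Step 1: cells that are hit are near cells that are occupied.}
Let $j<m$ and $L=2^{m-j}$. Give horizontal steps duration $a^{-2}$ and vertical steps duration $1$. From the first hit of a cell $Q$, run the walk until the elapsed duration first reaches at least $L^2/4$. The duration is then at most $L^2/2$. By Doob's inequality for $(X/a,Y)$, with conditional probability at least $1/2$ the walk stays in the block of nine cells around $Q$ during this period. If it does, and $Q$ was hit by time $\tau$, then the block contains either $Z_\tau$ or a cell with $r\ge1/36$. Hence
\begin{equation}\label{pq}
 p_j\le18(q_j+4^{-j})\qquad(j<m).
\end{equation}
In particular, $p_j\le C$ for all $j\le m$.

\smallskip\noindent\emph{Step 2: a concave functional.}
Put $\Phi(Q)=\sqrt{\rho_1(Q)}+\sqrt{\rho_2(Q)}$ and $\Phi_j=[\Phi]_j$. Define
\[
 d_i(Q)=\Phi(Q)-\avg_{Q'\in Q[i]}\Phi(Q')\ge0,\qquad
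 o_i(Q)=\avg_{Q'\in Q[i]}|\rho(Q')-\rho(Q)|.
\]
Then $[d_i]_j=\Phi_j-\Phi_{j+i}$. By Cauchy--Schwarz, $\Phi_j\le\sqrt{2p_j}$. A nonnegative function $f$ with average $\mu$ satisfies
\[
 (\avg|f-\mu|)^2\le\avg(\sqrt f-\sqrt\mu)^2\,\avg(\sqrt f+\sqrt\mu)^2
 \le8\mu^{3/2}\bigl(\sqrt\mu-\avg\sqrt f\bigr).
\]
Therefore
\begin{equation}\label{hell}
 o_i(Q)^2\le16\,r(Q)^{3/2}d_i(Q).
\end{equation}

\smallskip\noindent\emph{Step 3: a martingale for each cell.}
Fix $\varphi\in C_c^\infty((0,1)^2)$ with $\varphi(x,y)=x+y$ on $[1/8,7/8]^2$. Let $Q$ have lower left corner $(x_0,y_0)$ and height $L$ larger than a suitable constant. Set $\varphi_Q(x,y)=\varphi(\frac{x-x_0}{aL},\frac{y-y_0}L)$ and
\[
 c^Q_t=\frac{\varphi_Q(Z_t+e_{i_t})-\varphi_Q(Z_t-e_{i_t})}2,\qquad
 M^Q_t=\sum_{u<t}\sigma_{u+1}c^Q_u,\qquad A^Q_t=\sum_{u<t}(c^Q_u)^2 .
\]
Then $|c_t^Q|\le1/2$, and $c^Q_t=0$ unless $Z_t\in Q$. If $Q^*\in Q[2]$ corresponds to $[1/4,1/2)^2$, then
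\begin{equation}\label{A}
 r(Q^*)/16\le A^Q_\tau\le Cr(Q).
\end{equation}
We claim that if $Z_0,Z_\tau\notin Q$ and $Q[\ell]$ is defined, then
\begin{equation}\label{M}
 |M^Q_\tau|\le C\sum_{i=1}^\ell2^{-i}o_i(Q)+C2^{-\ell}r(Q).
\end{equation}
Indeed, \eqref{ito} gives $-2M^Q_\tau=\ip h{\Delta_1\varphi_Q}+\ip v{\Delta_2\varphi_Q}$. Let $f=(aL)^2\Delta_1\varphi_Q$, and let $f_i$ be obtained by averaging $f$ on each cell of $Q[i]$. Then $f_0=0$, $|f_i-f_{i-1}|\le C2^{-i}$, and $|f-f_\ell|\le C2^{-\ell}$. The function $f_i-f_{i-1}$ is constant on each cell of $Q[i]$ and has mean zero on $Q$. Hence
\[
 (aL)^{-2}|\ip h{f_i-f_{i-1}}|\le C2^{-i}o_i(Q),\qquad
 (aL)^{-2}|\ip h{f-f_\ell}|\le C2^{-\ell}r(Q).
\]
The term containing $v$ is treated in the same way. This proves \eqref{M}.

\smallskip\noindent\emph{Step 4: few cells have nearly constant density.}
Let $J=2^\ell$ be large with $3J\le m$, and let $J\le j<2J$. Let $\eps$ be a small constant. Call a cell $P$ of depth $j$ \emph{flat} if it contains neither $Z_0$ nor $Z_\tau$, and
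\[
 \frac1{36}\le r(P)\le J,\qquad d_{\ell+2}(P)\le\eps^3,\qquad
 \avg_{Q\in P[\ell]}\sum_{i=1}^\ell2^{-i}d_i(Q)\le\eps^3J^{-1/2}.
\]
We show that, for a suitable $\eps$ and all large $J$,
\begin{equation}\label{flat}
 [\one\{\text{flat}\}]_j\le C/J.
\end{equation}

Suppose that $P$ is flat, and write $r=r(P)$. By \eqref{hell}, $o_{\ell+2}(P)\le C\eps r$. By Markov's inequality, all but a fraction $C\eps$ of the cells $Q\in P[\ell]$ satisfy
\[
 \max_{Q'\in Q[2]}|\rho(Q')-\rho(P)|\le r/2,\qquad
 \sum_{i=1}^\ell2^{-i}d_i(Q)\le\eps^2J^{-1/2}.
\]
For these cells, \eqref{hell}--\eqref{M} and $r\le J$ give
\begin{equation}\label{regular}
 r/32\le A^Q_\tau\le C_1r,\qquad |M^Q_\tau|\le C(\eps+J^{-1/2})\sqrt r,
\end{equation}
where $C_1\ge36$ is a constant.

For deterministic $\theta\in(0,1]$, the process
\[
 \cos(\theta M^Q_t)\Big/\prod_{u<t}\cos(\theta c^Q_u)
\]
is a martingale. Stop it at $\tau$ or when $\theta^2A^Q_t$ first exceeds $1$, whichever is earlier, and call its final value $W^{Q,\theta}$. Then $|W^{Q,\theta}|\le C$, and $W^{Q,\theta}=1$ unless $Q$ is hit by time $\tau$. The martingales of different cells of one depth never move at the same step, so they are orthogonal. Consequently
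\begin{equation}\label{orth}
 \sum_{P\text{ of depth }j}\E\Bigl(\avg_{Q\in P[\ell]}(W^{Q,\theta}-1)\Bigr)^2
 \le C4^{-2\ell}\,\E N_{j+\ell}\le C4^j/J^2 .
\end{equation}

For a flat $P$, choose $\theta\in\{1,1/2,1/4,\dots\}$ with $1/4<\theta^2C_1r\le1$. This $\theta$ lies in a deterministic set of at most $C\ell$ values. Since $\cos x\le e^{-x^2/2}$ for $|x|\le1$, every $Q$ satisfying \eqref{regular} has
\[
 W^{Q,\theta}\ge e^{1/(256C_1)}\cos\bigl(C(\eps+J^{-1/2})\bigr).
\]
If $\eps$ is small and $J$ is large, it follows that $\avg_{Q\in P[\ell]}(W^{Q,\theta}-1)\ge c$. Summing \eqref{orth} over the possible values of $\theta$ proves \eqref{flat}.

\smallskip\noindent\emph{Step 5: recursion.}
A cell with $r\ge1/36$ is either flat or violates one of the other defining conditions. By \eqref{flat} and Markov's inequality,
\[
 q_j\le\frac CJ+C(\Phi_j-\Phi_{j+\ell+2})+C\sqrt J\sum_{i=1}^\ell2^{-i}(\Phi_{j+\ell}-\Phi_{j+\ell+i}).
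\]
Sum over $J\le j<2J$. Using \eqref{pq} and the monotonicity of $p_j$ and $\Phi_j$, we get
\[
 Jp_{2J}\le C+C(\ell+\sqrt J)\Phi_J\le C+C\sqrt{Jp_J}.
\]
By induction, $Jp_J\le C$ for all powers of two $J\le2m/3$. The monotonicity of $p_j$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:mart} and of the upper bound in Theorem \ref{t:range}]
For Theorem \ref{t:mart}, take $\tau=n$, $a=1$ and $j=m=\lceil\log_4n\rceil$.

For BERW, take $\tau=n$ and $a=\lfloor\gamma\log n\rfloor$, with $\gamma$ a small constant. Let $m$ be the least integer with $4^m\ge n/a^2+\E R_n$. For large $n$ we have $m\ge\frac12\log n$. Since $V=R_n\le aN_m$, Proposition \ref{p:cells} gives $\E R_n\le C\gamma(n/a^2+\E R_n)$. Choose $\gamma$ so that $C\gamma\le1/2$. Then
\begin{equation}\label{upper}
 \E R_n\le Cn/\log^2n\qquad(n\ge2),
\end{equation}
as required.
\end{proof}

\section{The lower bound}\label{s:lower}

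In this section $Z$ is BERW. The next proposition says that the part of $h$ above a level of order $\log^2n$ can be redistributed below that level. The redistributed mass lies almost entirely on the range and varies slowly in the horizontal direction.

\begin{prop}\label{p:spread}
For each $\eps\in(0,1)$ there is an integer $b$ such that the following holds for all large $n$ and all stopping times $\tau\le n$. Put $T=\lceil\log n\rceil$ and $\lambda=(bT)^2$. There is a random finitely supported function $G:\Z^2\to[0,2\lambda]$ such that
\begin{gather}
 \E\Bigl(\sum_z(h(z)-2\lambda)^+-\sum_zG(z)\Bigr)^+\le\eps n,\label{Ga}\\
 \E\ip{1-v}G\le\eps n,\label{Gb}\\
 \E\|D_1G\|_1\le Cn/T.\label{Gc}
\end{gather}
\end{prop}

We first construct the kernels used to integrate the noise.

\begin{lemma}\label{l:flow}
For each integer $a\ge1$ there are functions $K^a_1,K^a_2$ on $\Z^2$ with
\[
 |K^a_1|+a|K^a_2|\le Cm_a,\qquad\text{where }\ m_a(x,y)=(1+|x|/a+|y|)^{-1},
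\]
such that for all finitely supported $\zeta$ and $f$,
\begin{equation}\label{flow}
 \ip\zeta f=\ip{K^a_1*\zeta}{D_1f}+\ip{K^a_2*\zeta}{D_2f}.
\end{equation}
\end{lemma}

\begin{proof}
By summation by parts, \eqref{flow} holds if the divergence $\sum_i(K^a_i(z)-K^a_i(z-e_i))$ equals $-\one\{z=0\}$. For $a=1$ take $K_i=-\frac14D_i\mathfrak a$, where $\mathfrak a$ is the potential kernel of planar simple random walk. Its gradient is $O(1/(1+|z|))$ by \cite[Theorem 4.4.4]{LL}.

For general $a$, write $x=ak+u$ with $0\le u<a$, put $\vartheta=(u+1)/a$, and set
\begin{align*}
 K^a_1(x,y)&=(1-\vartheta)K_1(k-1,y)+\vartheta K_1(k,y)-(1-\vartheta)\one\{k=y=0\},\\
 K^a_2(x,y)&=K_2(k,y)/a.
\end{align*}
Without the indicator term, the divergence is $-1/a$ on $[0,a)\times\{0\}$ and zero elsewhere. The indicator term moves all of this to the origin. The size bound follows from the bound for $a=1$.
\end{proof}

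\begin{proof}[Proof of Proposition \ref{p:spread}]
Assume $Z_0=0$. Put $a=bT$, $a_k=2^ka$ and $\lambda_k=a_k^2$ for $k\ge0$, so that $\lambda_0=\lambda$. Take $n$ large enough that $a\le n$. All norms in this proof are taken over $B=[-n^4,n^4]^2\cap\Z^2$, and no constant depends on $b$.

\smallskip\noindent\emph{Step 1: the noise.}
Define
\[
 s=(K^a_1*\zeta_1)(\cdot-e_1),\qquad s'=K^a_2*\zeta_1,\qquad g=h+s.
\]
By \eqref{ito} and \eqref{flow}, every finitely supported $f$ satisfies
\begin{equation}\label{ito2}
 2f(Z_\tau)-2f(0)=\ip g{\Delta_1f}+\ip v{\Delta_2f}+\ip{s'}{D_1D_2f}+\ip{\zeta_2}{D_2f}.
\end{equation}
To handle the last term we will use
\[
 \Gamma_k=|K_1^{a_k}*\zeta_2|+a_k|K_2^{a_k}*\zeta_2|,\qquad
 \Theta=\sum_{k\ge0}a_k^{-2/3}\|\Gamma_k\|_6.
\]

Summing first over the horizontal coordinate gives
\begin{equation}\label{kernel}
 \sum_{|z|_\infty\le2n^4}m_{a_k}(z)^2\le Ca_kT.
\end{equation}
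For fixed $z$, both $s(z)$ and $as'(z)$ are martingale sums over the horizontal steps, with coefficients bounded by $Cm_a(z-Z_t)$. Hence
\[
 \E\|s\|_2^2\le CaTn,\qquad \E\|s'\|_2^2\le CTn/a.
\]
Similarly, the two terms of $\Gamma_k(z)$ are absolute values of martingale sums over the vertical steps. Burkholder's inequality, \eqref{kernel} and the bound $v\le1$ give, for $z\in B$,
\[
 \E\Gamma_k(z)^6\le C\,\E\Bigl(\sum_um_{a_k}(z-u)^2v(u)\Bigr)^3
 \le C(a_kT)^2\,\E\sum_um_{a_k}(z-u)^2v(u).
\]
Thus $\E\|\Gamma_k\|_6^6\le C(a_kT)^3\E V$. By Minkowski's inequality and \eqref{upper},
\[
 \E\Theta^6\le CT^3\,\E V\Bigl(\sum_{k\ge0}a_k^{-1/6}\Bigr)^6\le \frac{CT^3\,\E V}a\le \frac{Cn}b.
\]
Put
\[
 N=n+\|s\|_2^2/\lambda,\qquad \Xi=\|s\|_2^2/\lambda+\|s'\|_2^2+N/\lambda+\Theta^6 .
\]
We have shown that
\begin{equation}\label{noise}
 \E N\le Cn,\qquad \E\Xi\le Cn/b.
\end{equation}
The next three steps are deterministic.

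\smallskip\noindent\emph{Step 2: the obstacle problem.}
Let $\beta_k$ be the unique minimizer of
\[
 \tfrac12\ip{D_2\beta}{D_2\beta}+\ip{\lambda_k-g}\beta
\]
among nonnegative functions $\beta$ supported in $B$. Let $U_k=\{\beta_k>0\}$. The first-order conditions on $B$ are
\begin{equation}\label{obst}
 g+\Delta_2\beta_k\le\lambda_k,\qquad\text{with equality on }U_k.
\end{equation}
If $I$ is a maximal vertical interval in $U_k$, then $\sum_I\Delta_2\beta_k<0$, and so
\begin{equation}\label{interval}
 \lambda_k|I|<g(I).
\end{equation}

We check that the boundary of $B$ plays no role. We have $|g|\le Cn$ everywhere, and $|g|\le1/2$ outside a box of radius $Cn^2$. By \eqref{interval}, each such $I$ meets that box and has length at most $Cn^3$. Thus, for large $n$, the set $U_k$ is far from the boundary of $B$, and \eqref{obst} holds on all of $\Z^2$. It also follows from \eqref{interval} that $\beta_k=0$ for large $k$.

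Summing \eqref{interval} gives $\lambda_k|U_k|\le n+|U_k|^{1/2}\|s\|_2$. Therefore
\begin{equation}\label{U}
 |U_k|\le2N/\lambda_k.
\end{equation}
Off $U_k$ we have $\Delta_2\beta_k\ge0$. Together with \eqref{obst}, this shows that everywhere
\begin{equation}\label{twosided}
 -|s|\le g+\Delta_2\beta_k\le\lambda_k.
\end{equation}

\smallskip\noindent\emph{Step 3: an energy inequality.}
Set
\[
 W_k=\|D_1D_2\beta_k\|_2^2,\qquad W=\max_kW_k,\qquad L_k=\ip{1-v}{(\Delta_2\beta_k)^+}.
\]
The function $g+\Delta_2\beta_k-\lambda_k$ is nonpositive and vanishes on $U_k$. Off $U_k$ we have $\Delta_1\beta_k\ge0$. So the inner product of these two functions is nonpositive. Since $\sum\Delta_1\beta_k=0$, summation by parts gives
\begin{equation}\label{e1}
 \ip g{\Delta_1\beta_k}\le-\ip{\Delta_2\beta_k}{\Delta_1\beta_k}=-W_k.
\end{equation}

We now use the rule \eqref{rule}. On $\{v=0\}$ we have $g=s$, so there $(\Delta_2\beta_k)^-\le(|s|-\lambda_k)^+\le s^2/\lambda$. Since $\sum\Delta_2\beta_k=0$,
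\begin{equation}\label{e2}
 \ip v{\Delta_2\beta_k}=-\ip{1-v}{\Delta_2\beta_k}\le-L_k+\|s\|_2^2/\lambda.
\end{equation}
Summing $D_1D_2\beta_k$ over a quadrant and using \eqref{U}, we also get
\begin{equation}\label{e3}
 \beta_k(0)\le\|D_1D_2\beta_k\|_1\le C(NW/\lambda)^{1/2}.
\end{equation}
Take $f=\beta_k$ in \eqref{ito2}. As $\beta_k(Z_\tau)\ge0$, the estimates \eqref{e1}--\eqref{e3} yield
\begin{equation}\label{energy}
 W_k+L_k\le\Xi+C\sqrt{\Xi W}+\ip{\zeta_2}{D_2\beta_k}.
\end{equation}

\smallskip\noindent\emph{Step 4: the vertical noise.}
Write $\beta_k=\sum_{l\ge k}\psi_l$, where $\psi_l=\beta_l-\beta_{l+1}$. By \eqref{U}, the second differences of $\psi_l$ are supported on at most $CN/\lambda_l$ sites, all in $B$. By \eqref{twosided}, $|\Delta_2\psi_l|\le4\lambda_l+|s|$. Hence
\[
 \|D_1D_2\psi_l\|_2\le2\sqrt W,\qquad \|D_2D_2\psi_l\|_2\le Ca_l\sqrt N.
\]
Apply \eqref{flow} to $D_2\psi_l$ with aspect ratio $a_l$. H\"older's inequality with exponents $6,3,2$ gives
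\[
 |\ip{\zeta_2}{D_2\psi_l}|\le C\|\Gamma_l\|_6\,(N/\lambda_l)^{1/3}\,(N+W)^{1/2}.
\]
Summing over $l$, we obtain $|\ip{\zeta_2}{D_2\beta_k}|\le C\Theta(N+W)^{5/6}$. By \eqref{energy} and Young's inequality, for each $\eta\in(0,1/2]$ and all $k$,
\[
 W_k+L_k\le\eta(N+W)+C_\eta\Xi .
\]
Taking the maximum over $k$ bounds $W$, and substituting back gives $W+L_0\le4\eta N+4C_\eta\Xi$. By \eqref{noise}, we can choose first $\eta$ and then $b$ so that
\begin{equation}\label{small}
 \E(W+L_0+2\Xi)\le\eps n.
\end{equation}

\smallskip\noindent\emph{Step 5: the function $G$.}
Let $G=\min\{(\Delta_2\beta_0)^+,2\lambda\}$. Then $\ip{1-v}G\le L_0$, which gives \eqref{Gb}. Next,
\[
 \|D_1G\|_1\le\|D_1\Delta_2\beta_0\|_1\le2\|D_1D_2\beta_0\|_1,
\]
so \eqref{Gc} follows from \eqref{e3}, \eqref{noise} and \eqref{small}.

By \eqref{obst}, $(g-\lambda)^+\le(\Delta_2\beta_0)^-$ and $\Delta_2\beta_0\le\lambda+|s|$. Therefore
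\[
 (h-2\lambda)^+\le(\Delta_2\beta_0)^-+(|s|-\lambda)^+,\qquad
 (\Delta_2\beta_0)^+\le G+(|s|-\lambda)^+.
\]
The positive and negative parts of $\Delta_2\beta_0$ have equal sums. Summing over $B$ gives $\sum(h-2\lambda)^+\le\sum G+2\Xi$, which proves \eqref{Ga}.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{t:range}]
Take $\tau=n$. By \eqref{rule}, both $\sum\min(h,2\lambda)$ and $\ip vG$ are at most $2\lambda R_n$. Since $n=H+R_n$, the bounds \eqref{Ga} and \eqref{Gb} imply $\E(n-5\lambda R_n)^+\le2\eps n$. Thus, for all large $n$,
\[
 \PP\Bigl(R_n<\frac{n}{10b^2T^2}\Bigr)\le4\eps .
\]
Together with \eqref{upper}, this proves all assertions of the theorem.
\end{proof}

\section{Recurrence}\label{s:rec}

\subsection{Stacks and a maximum principle}

Place an infinite stack of instructions at each site. For BERW, the first instruction is $\pm e_2$ and all later ones are $\pm e_1$, with independent fair signs. Let $Z^x$ be the walk that starts at $x$ and follows the $k$-th instruction at $z$ on its $k$-th visit to $z$. Each walk $Z^x$ reads the same stacks from the beginning, and each is a BERW.

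Let $u_x(y)\in[0,\infty]$ be the total number of visits of $Z^x$ to $y$, counting time zero. Put $w(y)=u_y(y)$. The field $w$ is a translation-equivariant function of the stacks. The next lemma holds for arbitrary stacks on $\Z^d$.

\begin{lemma}\label{l:max}
For all $x$ and $y$, we have $u_x(y)\le w(y)$.
\end{lemma}

\begin{proof}
Suppose that $Z^x$ visits $y$ at least $k$ times. Colour the finitely many instructions that it uses before its $k$-th visit. Exactly $k-1$ of them are at $y$. For $z\ne y$, the number of coloured instructions pointing to $z$ is at most the number of coloured instructions at $z$.

Run $Z^y$ until it first needs an uncoloured instruction. If this happened at a site $z\ne y$, then $Z^y$ would have entered $z$, along distinct coloured instructions, more times than there are coloured instructions at $z$. That is impossible. So it happens at $y$, on the $k$-th visit of $Z^y$ to $y$.
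\end{proof}

For $\delta\in(0,1)$ and an integer $r\ge1$, let $\mathcal H_{\delta,r}(z)$ be the event that either $w(z)\ge r$, or some single walk $Z^x$ visits at least $(1-\delta)r$ of the sites $z+e_1,\dots,z+re_1$.

\begin{prop}\label{p:density}
For every $\delta\in(0,1)$, we have $\inf_{r\ge1}\PP(\mathcal H_{\delta,r}(0))>0$.
\end{prop}

We prove this in the next two subsections.

\subsection{One walk}

For $j\ge1$, let $a_j=2^{\lfloor\log_2j\rfloor}$. The \emph{$j$-boxes} are the grid translates of $[0,a_j2^j)\times[0,2^j)$. For $i<j$, every $j$-box is a union of $i$-boxes.

A \emph{$j$-run} is a BERW started at the centre of a $j$-box. It is stopped at time $n_j=\lfloor\gamma a_j^24^j\rfloor$, or on reaching a site with a neighbour outside the box, whichever is earlier. By \eqref{upper}, a $j$-run satisfies $\E(H/a_j^2+V)\le C\gamma4^j$ for large $j$. By Doob's inequality, it stops before time $n_j$ with probability at most $C\gamma$. Also $\E V=o(n_j)$. We can therefore fix an absolute constant $\gamma>0$ such that, for large $j$,
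\begin{equation}\label{run}
 \E(H/a_j^2+V)\le4^j,\qquad \E H\ge n_j/3.
\end{equation}

Given $\delta$ and $r$, call $z$ \emph{heavy} for a run if $v(z)=1$ and
\[
 h(z)\ge r\qquad\text{or}\qquad\sum_{i=1}^r\bigl(1-v(z+ie_1)\bigr)\le\delta r.
\]

\begin{lemma}\label{l:heavy}
For each $\delta\in(0,1)$ there is $c_\delta>0$ such that, for every $r$ and all $j\ge j_0(\delta,r)$, the expected number of heavy sites of a $j$-run is at least $c_\delta4^j$.
\end{lemma}

\begin{proof}
Let $K$ be the number of heavy sites. Apply Proposition \ref{p:spread} with $n=n_j$ and $\eps=\delta/18$. First,
\[
 \sum_z\min(h(z),2\lambda)\le2\lambda K+rV.
\]
Next, the sum of $G$ over the sites with $v=1$ that are not heavy is at most
\[
 \frac1{\delta r}\sum_{i=1}^r\sum_zG(z)\bigl(1-v(z+ie_1)\bigr)
 \le\frac{\ip{1-v}G+r\|D_1G\|_1}\delta .
\]
The sum of $G$ over all other sites is at most $2\lambda K+\ip{1-v}G$. Combining these bounds with \eqref{Ga}--\eqref{Gc}, \eqref{upper} and \eqref{run} gives
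\[
 \frac n3\le\E H\le4\lambda\,\E K+\frac{3\eps n}\delta+\frac{Crn}{\delta T}.
\]
For large $j$ it follows that $\E K\ge n/(28\lambda)$. Since $T\le Ca_j$ and $b$ depends only on $\delta$, this is at least $c_\delta4^j$.
\end{proof}

\subsection{Many walks}

\begin{proof}[Proof of Proposition \ref{p:density}]
Fix $\delta$ and $r$. Take $J$ so large that \eqref{run} and Lemma \ref{l:heavy} apply for all $j\ge J$. Fix one $J^2$-box $B_*$. For $J\le j\le J^2$, mark each $j$-box in $B_*$ with probability $\eta=c_0/\log J$, where $c_0$ is a small absolute constant. The marks are independent of each other and of the stacks.

Go through the levels $j=J^2,J^2-1,\dots,J$. Call a $j$-box \emph{fresh} if no run from a higher level has hit it. In each fresh marked $j$-box, perform a $j$-run using the stacks.

Earlier runs have read no instruction in a fresh box. So, conditionally on the marks and the earlier runs, each new run has the law of an ordinary $j$-run. It is also an initial segment of $Z^x$, where $x$ is its starting point. Different runs have disjoint ranges.

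Let $i<j$. Apply Proposition \ref{p:cells} with $a=a_j$ and $m=j$, which is allowed by \eqref{run}. Every $i$-box lies in one cell of depth $j-i$. Hence a $j$-run hits, in expectation, a fraction at most $C/(j-i+1)$ of the $i$-boxes in its $j$-box. The expected fraction of $i$-boxes in $B_*$ that are not fresh is therefore at most
\[
 \eta\sum_{j=i+1}^{J^2}\frac C{j-i+1}\le2Cc_0\le\frac12,
\]
if $c_0$ is small enough.

The mark of a box is independent of whether it is fresh. By Lemma \ref{l:heavy} and the disjointness of the ranges, the expected number of sites that are heavy for some run is at least
\[
 \sum_{j=J}^{J^2}\frac{|B_*|}{a_j4^j}\cdot\frac\eta2\cdot c_\delta4^j
 \ge\frac{c_\delta\eta|B_*|}2\sum_{j=J}^{J^2}\frac1j\ge\frac{c_0c_\delta}2|B_*|.
\]
If $z$ is heavy for some run, then $\mathcal H_{\delta,r}(z)$ occurs, by Lemma \ref{l:max}. By stationarity, $\PP(\mathcal H_{\delta,r}(0))\ge c_0c_\delta/2$. This bound does not depend on $r$.
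\end{proof}

\subsection{Proof of Theorem \ref{t:rec}}

Suppose that $\PP(w(0)<\infty)>0$. Almost surely, every stack contains both $e_1$ and $-e_1$ infinitely often. So a walk that visits one site infinitely often visits every site of that row infinitely often. By Lemma \ref{l:max}, the event $\{w(0)<\infty\}$ is then almost surely invariant under horizontal shifts. By ergodicity, $w$ is almost surely finite everywhere.

Identify the horizontal axis with $\Z$. Let $\alpha(i)$ be the number of vertical neighbours of $i$ whose first instruction points to $i$. The variables $\alpha(i)$ are independent with law $\mathrm{Bin}(2,1/2)$. Call an interval $I=\{i+1,\dots,i+k\}$ \emph{blocked} if
\[
 \alpha(I)+w(i)+w(i+k+1)<k-1.
\]
No walk $Z^x$ visits every site of a blocked interval. Such a walk would leave $I$ vertically $k$ times, so it would enter $I$ at least $k-1$ times. But it enters vertically at most $\alpha(I)$ times. By Lemma \ref{l:max}, it enters horizontally at most $w(i)+w(i+k+1)$ times.

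We next show that blocked intervals exist. Choose $M$ with $\PP(w(0)\le M)>0$. By the ergodic theorem, almost surely, for every large $n$ there is $k\in[n,2n]$ with $w(k+1)\le M$. By Donsker's theorem, the probability of the event
\[
 \max_{n\le k\le2n}\sum_{i=1}^k(\alpha(i)-1)\le-\sqrt n
\]
has a positive limit. So with positive probability this event occurs for infinitely many $n$. In that case, almost surely $\{1,\dots,k\}$ is blocked for some $k$. Thus there is a deterministic $k$ with
\[
 p:=\PP(\{1,\dots,k\}\text{ is blocked})>0.
\]

By the ergodic theorem, with probability tending to one as $r\to\infty$, the interval $\{1,\dots,r\}$ contains at least $pr/2$ blocked intervals of length $k$. Each site lies in at most $k$ of them. On this event, every walk $Z^x$ misses at least $pr/(2k)$ sites of $\{1,\dots,r\}$. Also $\PP(w(0)\ge r)\to0$. For $\delta=p/(3k)$ we conclude that $\PP(\mathcal H_{\delta,r}(0))\to0$, which contradicts Proposition \ref{p:density}.

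Hence BERW almost surely returns to its starting point infinitely often. By \cite[Theorem 1.1]{AHR}, the set of sites that it visits infinitely often is almost surely either empty or all of $\Z^2$. This proves the theorem. \qed

\section{Uniformly elliptic balanced cookies}\label{s:polya}

We now prove Theorem \ref{t:polya}. In this section constants may depend on $d$ and $\kappa$. Call a nearest-neighbour Markov kernel $P$ on $\Z^d$ \emph{admissible} if $P(z,z+e)=P(z,z-e)\ge\kappa$ for all $z$ and all unit vectors $e$. We use two known facts.
\begin{enumerate}
\item[(F1)] If $d=2$ and $P$ is a stationary ergodic random admissible kernel, then its Markov chain is almost surely recurrent \cite[Theorem 3.3.22]{Zei}.
\item[(F2)] If $P$ is admissible and $f\ge0$ is $P$-harmonic on a ball of radius $2R$, then $\max f\le C\min f$ on the concentric ball of radius $R$ \cite{KT,La}.
\end{enumerate}

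Given $\omega$, let the $i$-th instruction at $z$ have law $\omega(z,\cdot,i)$. We generate all instructions from an independent i.i.d.\ family of uniform variables. Then the environment and the stacks are jointly stationary and ergodic. Define $Z^x$ and $w$ as before.

For a finite set $\Lambda$ and $y\in\Lambda$, let $w_\Lambda(y)$ be the number of visits of $Z^y$ to $y$ before it leaves $\Lambda$. Then $w_\Lambda\uparrow w$ as $\Lambda\uparrow\Z^d$. Consider the Markov chain with the random transition probabilities
\[
 P_\Lambda(z,z+e)=\omega(z,e,w_\Lambda(z))\qquad(z\in\Lambda),
\]
killed on leaving $\Lambda$. Let $\mathcal G_\Lambda$ be its Green function. Write $\PP_\omega$ and $\E_\omega$ for probability and expectation over the stacks, with $\omega$ fixed.

\begin{lemma}\label{l:det}
For $y\in\Lambda$ and $k\ge1$,
\[
 \E_\omega\bigl[\mathcal G_\Lambda(y,y)\,\one\{w_\Lambda(y)=k\}\bigr]=\PP_\omega(w_\Lambda(y)\ge k).
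\]
In particular, $\E_\omega\mathcal G_\Lambda(y,y)=\E_\omega w_\Lambda(y)$.
\end{lemma}

\begin{proof}
If the top instructions form a directed cycle in $\Lambda$, we may \emph{pop} the cycle by removing these instructions. Wilson \cite{W} proved that if one maximal sequence of pops is finite, then all are, and all remove the same instructions. This is a deterministic statement about stacks.

One maximal sequence is obtained by running walks from the sites of $\Lambda$ in turn, following top instructions and popping loops as they close. By ellipticity it terminates almost surely. If we begin at $y$, one instruction is removed at $y$ for each return of $Z^y$ before it exits. After that, $y$ lies on a path of top instructions leading out of $\Lambda$ and is never popped again. Thus exactly $w_\Lambda(y)-1$ instructions are removed at $y$. Since the order is irrelevant, this holds simultaneously for all $y\in\Lambda$.

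Call a family $\mathcal C=(\mathcal C_z)_{z\in\Lambda}$ of finite lists of instructions \emph{removable} if it can be exhausted by popping cycles. Let $\pi(\mathcal C)$ be the $\PP_\omega$-probability that the stacks begin with these lists. Let $P^{\mathcal C}(z,z+e)=\omega(z,e,|\mathcal C_z|+1)$. By the matrix-tree theorem, for $A\subset\Lambda$, independent instructions with laws $P^{\mathcal C}$ form no cycle in $A$ with probability $\det(I-P^{\mathcal C})_A$, the principal minor on $A$. Hence a removable family $\mathcal C$ is exactly the removed family with probability $\pi(\mathcal C)\det(I-P^{\mathcal C})_\Lambda$.

On that event, Cramer's rule gives
\[
 \mathcal G_\Lambda(y,y)=\frac{\det(I-P^{\mathcal C})_{\Lambda\setminus\{y\}}}{\det(I-P^{\mathcal C})_\Lambda}.
\]
The expectation in the lemma therefore equals
\[
 \sum_{\mathcal C\text{ removable},\ |\mathcal C_y|=k-1}\pi(\mathcal C)\det(I-P^{\mathcal C})_{\Lambda\setminus\{y\}}.
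\]
Now modify the stacks by replacing the $k$-th instruction at $y$ with a jump out of $\Lambda$. Each summand is the probability that $\mathcal C$ is the removed family of the modified stacks. So the sum is the probability that exactly $k-1$ instructions are removed at $y$ from the modified stacks. This happens if and only if $w_\Lambda(y)\ge k$ for the original stacks.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:polya} for $d=2$]
By uniform ellipticity, almost surely each stack contains each direction infinitely often. So a walk that visits one site infinitely often visits all sites infinitely often. By Lemma \ref{l:max} and ergodicity, either $w\equiv\infty$ almost surely, or $w$ is almost surely finite everywhere. The first alternative is the desired conclusion.

Suppose that the second holds. Then $P(z,z+e)=\omega(z,e,w(z))$ is a stationary ergodic admissible kernel. As the cube $\Lambda$ increases to $\Z^2$, the kernel $P_\Lambda$ eventually agrees with $P$ on any given finite set. By (F1), $\mathcal G_\Lambda(0,0)\to\infty$ almost surely. But Lemma \ref{l:det} gives
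\[
 \E\bigl[\mathcal G_\Lambda(0,0)\,\one\{w_\Lambda(0)=k\}\bigr]\le1.
\]
By Fatou's lemma, $\PP(w(0)=k)=0$ for every finite $k$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:polya} for $d\ge3$]
Fix any admissible kernel, and let $G_A$ be its Green function killed on leaving $A$. We claim that for every cube $\Lambda$,
\begin{equation}\label{trace}
 \sum_{y\in\Lambda}G_\Lambda(y,y)\le C|\Lambda|.
\end{equation}
Write $B(y,R)=\{x:|x-y|_\infty<R\}$ and $g_R(y)=G_{B(y,R)}(y,y)$. By the strong Markov property,
\[
 g_{2R}(y)-g_R(y)\le\max_{|x-y|_\infty=R}G_{B(y,2R)}(x,y).
\]
Tile $\Z^d$ by cubes $Q$ of side $R$. For each $Q$, choose $x_Q$ with $2R\le|x_Q-y|_\infty\le4R$ for all $y\in Q$, and let $Q^+=B(x_Q,20R)$. For $y\in Q$, the function $G_{Q^+}(\cdot,y)$ dominates $G_{B(y,2R)}(\cdot,y)$ and is harmonic on $B(y,16R)\setminus\{y\}$. For $R$ larger than a constant $R_0$, we apply (F2) along a chain of boundedly many balls and get
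\[
 g_{2R}(y)-g_R(y)\le CG_{Q^+}(x_Q,y).
\]
The chain is a martingale with unit steps, so its mean exit time from $Q^+$ is at most $CR^2$. Hence the sum of the right side over $y\in Q$ is at most $CR^2$. If $R$ is at most the side of $\Lambda$, it follows that
\[
 \sum_{y\in\Lambda}\bigl(g_{2R}(y)-g_R(y)\bigr)\le C|\Lambda|R^{2-d}.
\]
The exit time bound also gives $g_R\le C$ for $R\le2R_0$. Finally, $G_\Lambda(y,y)\le g_R(y)$ once $R$ is at least the side of $\Lambda$. Since $d\ge3$, summing over powers of two proves \eqref{trace}.

Apply \eqref{trace} to $P_\Lambda$, extended by simple random walk outside $\Lambda$. By Lemma \ref{l:det},
\[
 \sum_{y\in\Lambda}\E w_\Lambda(y)\le C|\Lambda|.
\]
If $B(y,R)\subset\Lambda$, then stationarity gives $\E w_\Lambda(y)\ge\E w_{B(0,R)}(0)$. Letting first $\Lambda\uparrow\Z^d$ and then $R\to\infty$, we obtain $\E w(0)\le C$. By Lemma \ref{l:max} and stationarity, $\E u_0(y)\le C$ for every $y$.
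\end{proof}

\end{document}
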